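\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\def\R{\mathbb{R}}
\def\esf{\mathbb{S}}
\def\ve{\varepsilon}
\def\de{\delta}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\par\smallskip\noindent{\it #1.}\hskip\labelsep}
{\hfill$\Box$\par\medskip}

\title{The Morse index and the conformal energy of\\ harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local theorem and a global one for harmonic maps $u$ from a closed manifold
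$M$ of dimension $3\leq n\leq 6$ into a round sphere $\esf^k$. The local theorem bounds
the gradient of $u$ in the hole of any sufficiently wide annulus on which $u$ satisfies
a stability inequality. We deduce from it that, for $k\geq n$, the Morse index of $u$
is comparable to $k\int_M|du|^n$, with constants that depend only on $M$. This
reverses the Cwikel--Lieb--Rozenblum inequality. As applications, we extend the
stabilization theorem of Karpukhin and Stern to maps of arbitrary index, and we bound
linearly in $m$ the multiplicity of the $m$-th eigenvalue of a maximizing density.
\end{abstract}

\section{Introduction.}

This paper studies how far the Morse index of a harmonic map controls the map when the
domain has dimension $n\geq 3$. We begin with a gradient estimate that only requires
stability on an annulus (Theorem~\ref{annulus}). Its main consequence is the {\it Index
Comparison Theorem} (Theorem~\ref{main}): for $n\leq 6$, the index of a sphere-valued
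harmonic map $u$ has the same size as its conformally invariant energy
\[
E_n(u)=\int_M|du|^n ,
\]
and the comparison is uniform in the dimension of the sphere. It follows that a harmonic
map into $\esf^k$ with Morse index at most $mk$ lies in a great sphere of dimension at
most $Cm$, however large $k$ is; see Theorem~\ref{stab}. This solves a stabilization
problem left open by Karpukhin and Stern~\cite{ks}.

We fix the following notation. $M$ is a closed, connected Riemannian manifold of dimension
$n\geq 3$. We write $B(x,t)$ for its open metric balls and
$A(x;s,t)=\{ y\ |\ s<d(x,y)<t\}$ for its annuli. The target $N$ is a closed Riemannian
manifold, isometrically embedded in a Euclidean space. Harmonic maps are smooth unless
they are called {\it stationary.} The {\it regularity scale} of a harmonic map
$u\colon M\to N$ is
\[
r_u(x)=\sup\{ t\in(0,1]\ |\ t\,|du|\leq 1\mbox{ on }B(x,t)\} .
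\]
It is a positive $1$-Lipschitz function, and $|du|\leq 1/r_u$. We denote by $I_u$ the
second variation of the Dirichlet energy at $u$, and by $\ind_E(u)$, $\nul_E(u)$ its
index and nullity. When $N$ is the unit sphere $\esf^k\subset\R^{k+1}$, the equation is
$\Delta u+|du|^2u=0$, and
\[
I_u(X)=\sum_{a=1}^{k+1}Q_u(X^a)\quad\mbox{for }X\perp u,\qquad\mbox{where}\quad
Q_u(f)=\int \left(|\nabla f|^2-|du|^2f^2\right).
\]
The index and nullity of $Q_u$ are the {\it spectral} index and nullity $\ind_S(u)$,
$\nul_S(u)$; see Karpukhin~\cite{ka}.

\begin{definition}
{\rm Let $u$ be a harmonic map and let $\Omega$ be an open subset of its domain.
\begin{enumerate}
\item $u$ is {\it stable} on $\Omega$ if $I_u\geq 0$ on variations with compact support
in $\Omega$.
\item Given $\de>0$, $u$ is {\it $\de$-stable} on $\Omega$ if
$\de\int|du|^2f^2\leq\int|\nabla f|^2$ for all Lipschitz functions $f$ with compact
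support in $\Omega$.
\item $N$ has the {\it Liouville property in dimension $n$} if every stable harmonic map
from $\R^n-\{0\}$ to $N$ is constant.
\end{enumerate}}
\end{definition}

\begin{theorem}[Stable Annulus Theorem]
\label{annulus}
\mbox{}
\begin{enumerate}
\item If $n\leq 6$, there is $\Lambda\geq 2$, depending only on $M$, with the following
property. For any $k$, if a harmonic map $u\colon M\to\esf^k$ is $\frac{19}{20}$-stable on
$A(x;s,\Lambda s)$ and $0<s\leq\Lambda^{-2}$, then $r_u(x)>s$.
\item If $N$ has the Liouville property in dimension $n$, there is $\Lambda\geq 2$,
depending only on $M$ and $N$, such that the same conclusion holds for harmonic maps
$u\colon M\to N$ that are stable on $A(x;s,\Lambda s)$, $0<s\leq\Lambda^{-2}$.
\end{enumerate}
\end{theorem}

No energy bound is assumed, and nothing is assumed about the index of $u$ on $B(x,s)$.
Thus a point where the gradient is large is surrounded by unstable annuli at every larger
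scale. We will show that a fixed proportion of these annuli can be chosen pairwise
disjoint, which leads to our main result.

\begin{theorem}[Index Comparison Theorem]
\label{main}
Suppose that $3\leq n\leq 6$. There is $C>0$, depending only on $M$, such that for every
$k\geq 1$ and every non-constant harmonic map $u\colon M\to\esf^k$:
\begin{enumerate}
\item $C^{-1}E_n(u)\leq\ind_S(u)\leq\ind_S(u)+\nul_S(u)\leq C\,E_n(u)$.
\item If $k\geq n$, then
$C^{-1}k\,E_n(u)\leq\ind_E(u)\leq\ind_E(u)+\nul_E(u)\leq C\,k\,E_n(u)$.
\item $\int_Mr_u^{-n}\leq C\ind_S(u)$ and $\max_M|du|\leq e^{C\ind_S(u)}$.
\end{enumerate}
\end{theorem}

The upper bounds in items~1 and~2 come from the Cwikel--Lieb--Rozenblum inequality, and the
content of the theorem is in the lower bounds. They have no analogue for general
potentials: truncations of $V=\ve\, d(x,\cdot)^{-2}$ give Schr\"odinger operators of bounded
index with $\int V^{n/2}$ arbitrarily large. What holds in general is the estimate of
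Grigor'yan, Netrusov and Yau~\cite{gny}, which here reads
$\int|du|^2\leq C\ind_S(u)^{2/n}$; item~1 implies it by H\"older's inequality. The closest
earlier work on harmonic maps is that of Karpukhin and Stern~\cite{ks}, who proved
compactness results under index bounds, together with integral gradient estimates
independent of $k$ when $n\leq 5$ and $\ind_E(u)\leq k+1$. Vinokurov~\cite{vi} developed
the regularity theory for maps of finite spectral index into the Hilbert sphere. To our
knowledge, no estimate of $E_n(u)$ with an explicit dependence on the index was available.
Theorem~\ref{main} is a counterpart of the comparison between index and total curvature
for minimal surfaces in $\R^3$, for which we refer to Chodosh and Maximo~\cite{cm}.

The same method applies to other targets, if the constant may depend on them.

\begin{theorem}
\label{general}
If $N$ has the Liouville property in dimension $n$, there is $C>0$, depending only on $M$
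and $N$, such that every harmonic map $u\colon M\to N$ satisfies
\[
E_n(u)\leq\int_Mr_u^{-n}\leq C\,(1+\ind_E(u)),\qquad
\ind_E(u)+\nul_E(u)\leq C\,(1+E_n(u)).
\]
\end{theorem}

\section{Preliminaries.}

We state first the three known theorems on which the paper relies, and then we prove two
elementary lemmas. The letter $C$ denotes positive constants that may change from line to
line. Once a point $x$ is fixed, $r$ stands for $d(x,\cdot)$.

\begin{theorem}[Monotonicity formula~\cite{pr,sc}]
\label{mono}
There are $a\geq 0$ and $r_0\in(0,1)$, depending only on $M$, such that for every harmonic
map $u$ from $M$ into any target, the function
$\Theta(x,t)=e^{at}t^{2-n}\int_{B(x,t)}|du|^2$ satisfies
\[
\Theta(x,t)-\Theta(x,s)\geq 2\int_{A(x;s,t)}r^{2-n}|\partial_ru|^2,\qquad 0<s<t\leq r_0.
\]
\end{theorem}

We take $r_0$ less than half the injectivity radius of $M$, and such that $e^{ar_0}\leq 3/2$.

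\begin{theorem}[Cwikel--Lieb--Rozenblum inequality, see~\cite{ly,ls}]
\label{clr}
For each continuous $V\geq 0$ on $M$, the number of non-positive eigenvalues of
$-\Delta-V$ is at most $C(1+\int_MV^{n/2})$, where $C$ depends only on $M$.
\end{theorem}

A weakly harmonic map of class $W^{1,2}_{\rm loc}$ is called {\it stationary} if it is also
critical under compactly supported variations of the domain.

\begin{theorem}[\cite{hw,lw,li}]
\label{reg}
Let $k\geq 3$.
\begin{enumerate}
\item A sequence of stable stationary harmonic maps $\R^n\to\esf^k$ with locally uniformly
bounded energy has a subsequence that converges strongly in $W^{1,2}_{\rm loc}$ to a stable
stationary harmonic map.
\item If $n\leq\min\{k,6\}$, then every stable stationary harmonic map $\R^n\to\esf^k$ is
smooth.
\end{enumerate}
\end{theorem}

Item~1 is due to Hong and Wang~\cite{hw}; see also~\cite{lw}. Item~2 is due to Lin and
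Wang~\cite{lw}, except for the four cases $n=6\leq k\leq 9$, which are in the recent
preprint of Li~\cite{li}. We only use Theorem~\ref{reg} to prove item~2 of
Theorem~\ref{main} for $k<120$.

The next lemma is a form of Schoen's small energy estimate~\cite{sc}. We include its proof
because the constant must not depend on $k$. Let
\[
e(x,t)=t^{2-n}\int_{A(x;t,2t)}|du|^2 .
\]

\begin{lemma}
\label{eps}
Let $u\colon M\to N$ be harmonic and let $2t\leq r_0$. Then $\Theta(x,t)\leq 5\,e(x,t)$.
Moreover, there is $\ve_0>0$, depending only on $M$ and on an upper bound for the sectional
curvature of $N$, such that $e(x,t)\leq\ve_0$ implies $r_u(x)\geq t/4$.
\end{lemma}
\begin{proof}
By Theorem~\ref{mono}, the energy in $B(x,t)$ is at most $\frac32\,2^{2-n}\leq\frac34$ times
the energy in $B(x,2t)$. Hence it is at most three times the energy in $A(x;t,2t)$, and the
first assertion follows.

Let $y$ maximize $\left(\frac t2-d(x,\cdot)\right)|du|$ on $\overline B(x,t/2)$. If the
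maximum is at most $1$, then $r_u(x)\geq t/4$. Otherwise, put $\lambda=|du|(y)$ and
$\sigma=\frac1{2\lambda}$. Then $\sigma<\frac12\left(\frac t2-d(x,y)\right)$, and so
$|du|\leq 2\lambda$ on $B(y,\sigma)$. On this ball the Bochner formula gives
$\Delta|du|^2\geq-C\sigma^{-2}|du|^2$. By the mean value inequality and Theorem~\ref{mono},
\[
\textstyle\frac14=\sigma^2\lambda^2\leq C\,\Theta(y,\sigma)\leq C\,\Theta(y,t/2)
\leq C\,\Theta(x,t)\leq C\ve_0 ,
\]
which is false for $\ve_0$ small.
\end{proof}

To pass from functions to variations of the map, we use the conformal vector fields of the
sphere, as in Leung~\cite{le}, El Soufi~\cite{es} and~\cite{su,ks}.

\begin{lemma}
\label{fields}
Let $u$ be a harmonic map into $\esf^k$, $k\geq 3$.
\begin{enumerate}
\item If $u$ is stable on $\Omega$, then it is $\frac13$-stable on $\Omega$.
\item Let $0\leq\de<1$, and let $f$ be a Lipschitz function with compact support such that
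$J=\int|du|^2f^2>0$ and $\int|\nabla f|^2\leq\de J$. Then $I_u$ is negative definite on a
space of variations, supported in the support of $f$, of dimension at least
$k+1-\frac3{1-\de}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in\R^{k+1}$, let $u_v=\langle u,v\rangle$ and $X_v=f(v-u_vu)$. As
$\frac12\Delta u_v^2=|\nabla u_v|^2-|du|^2u_v^2$, an integration by parts gives
\[
I_u(X_v)=\int\left(|\nabla f|^2-|du|^2f^2\right)(|v|^2-u_v^2)+2\int f^2|\nabla u_v|^2 .
\]
The trace of this quadratic form in $v$ is $k\int|\nabla f|^2-(k-2)\int|du|^2f^2$, which
proves item~1. Under the hypotheses of item~2,
\[
I_u(X_v)\leq-(1-\de)J|v|^2+\int f^2\left(|du|^2u_v^2+2|\nabla u_v|^2\right).
\]
The last integral is a non-negative quadratic form in $v$ with trace $3J$. At most
$\frac3{1-\de}$ of its eigenvalues are greater than or equal to $(1-\de)J$, and
$I_u(X_v)<0$ for every $v\neq 0$ in the span of the remaining eigenvectors.
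\end{proof}

\section{Proof of the Stable Annulus Theorem.}

Since the target in item~1 is not fixed, we prove that item by integral estimates, without
taking limits. The first step follows the method of Schoen, Simon and Yau~\cite{ssy}, which
was applied to harmonic maps in~\cite{su,ks}. The second step adapts the instability
computation of Schoen and Uhlenbeck~\cite{su} for homogeneous maps to maps that are not
homogeneous. The resulting error will be controlled by the monotonicity formula.

\begin{proof}[Proof of item~1 of Theorem~\ref{annulus}]
In this proof all constants depend only on $M$. Let $\de=\frac{19}{20}$ and $\Lambda=2^L$,
where $L\geq 12$ is an integer, to be chosen, with $\Lambda^{-1}\leq r_0$. Define
\[
w=|du|,\quad W=rw,\quad d\mu=r^{-n}d\Vol,\quad
A_i=A(x;2^is,2^{i+1}s),\quad 0\leq i\leq L-1 .
\]
Observe that $\mu(A_i)\leq C$. We write $\nabla^2u$ for the Hessian of $u$ as an
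$\R^{k+1}$-valued function.

\smallskip\noindent{\it Step 1: estimates on each $A_i$.}
The Bochner formula for the components of $u$ is
\begin{equation}
\label{bochner}
\tfrac12\Delta w^2=|\nabla^2u|^2-w^4+\sum_a\Ric(\nabla u^a,\nabla u^a).
\end{equation}
The component of $\nabla^2u(X,Y)$ along $u$ is $-\langle du(X),du(Y)\rangle$, a tensor with
squared norm at least $w^4/n\geq w^4/6$. The component orthogonal to $u$ has norm at least
$|\nabla w|$. Therefore, almost everywhere,
\begin{equation}
\label{kato}
\tfrac12\Delta w^2\geq|\nabla w|^2-\tfrac56w^4-Cw^2 .
\end{equation}
For a Lipschitz function $\eta$ with compact support in $A(x;s,\Lambda s)$, put
\[
J_1=\int w|\nabla w|^2\eta^2,\qquad J_2=\int w^5\eta^2,\qquad
J_3=\int w^3(|\nabla\eta|^2+\eta^2).
\]
Integrating (\ref{kato}) against $w\eta^2$, and applying $\de$-stability to $w^{3/2}\eta$,
we obtain respectively
\[
2J_1\leq\tfrac56J_2+2\sqrt{J_1J_3}+CJ_3,\qquad
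\de J_2\leq\tfrac94J_1+3\sqrt{J_1J_3}+J_3 .
\]
Since $\frac56\cdot\frac{20}{19}\cdot\frac94=\frac{75}{38}<2$, it follows that
$J_1\leq CJ_3$, and then $J_2\leq CJ_3$. Taking $\eta=\zeta^{5/2}$ with $\zeta\geq 0$,
H\"older's inequality yields $\int w^5\zeta^5\leq C\int(|\nabla\zeta|+\zeta)^5$. With a
standard cut-off function $\zeta$ equal to $1$ on $A_i$, this gives
\begin{equation}
\label{L5}
\int_{A_i}W^5\,d\mu\leq C,\qquad 1\leq i\leq L-2 .
\end{equation}
Integrating (\ref{bochner}) against $\zeta^2$ and using $|\nabla w|\leq|\nabla^2u|$, we have
$\int|\nabla^2u|^2\zeta^2\leq C\int\left(w^4\zeta^2+w^2\zeta^2+w^2|\nabla\zeta|^2\right)$.
Hence by (\ref{L5}),
\begin{equation}
\label{hess}
\int_{A_i}r^4|\nabla^2u|^2\,d\mu\leq C,\qquad 2\leq i\leq L-3 .
\end{equation}
Also, (\ref{L5}) and Lemma~\ref{eps} give $\Theta(x,2^{L-2}s)\leq C$. By Theorem~\ref{mono},
\begin{equation}
\label{radial}
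\int_{A(x;s,2^{L-2}s)}|r\,\partial_ru|^2\,d\mu\leq C .
\end{equation}

\smallskip\noindent{\it Step 2: an inequality for the angular derivative.}
The one-form $\xi=r\,dr$ is smooth on $B(x,r_0)$, and it satisfies
$|\nabla\xi-g|\leq Cr$ and $|\nabla^2\xi|\leq C$, where $g$ is the metric of $M$. Consider
the $\R^{k+1}$-valued two-form $F=\xi\wedge du$. Its norm is
\[
f=|F|=r\,|d_Tu|\leq W,
\]
where $d_Tu$ is the restriction of $du$ to the tangent space $T$ of the sphere centered at
$x$. Let $e_1,\dots,e_n$ be an orthonormal frame with $e_n=\partial_r$, and let
$e^1,\dots,e^n$ be the dual frame. Then
\begin{equation}
\label{dF}
\nabla_iF=e^i\wedge du+\xi\wedge\nabla_idu+O(rw).
\end{equation}
For the rough Laplacian we have $\Delta du=-w^2du-(dw^2)\,u+O(w)$. As
$\sum_ie^i\wedge\nabla_idu=0$, we deduce that
$\Delta F=-w^2F-(\xi\wedge dw^2)\,u+O(w+r|\nabla^2u|)$. Since $\langle F,u\rangle=0$,
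\begin{equation}
\label{lapF}
\langle\Delta F,F\rangle\geq-w^2f^2-Crw\,(w+r|\nabla^2u|).
\end{equation}

To estimate $|\nabla F|^2$ from below, we project $\nabla_iF$ onto three mutually orthogonal
subspaces, and we add the squared norms over $i$.
\begin{itemize}
\item The line spanned by $F$, which lies in $(dr\wedge T^*)\otimes u^\perp$, contributes
$|\nabla f|^2$ almost everywhere.
\item On $\Lambda^2T^*M\otimes\R u$ the projection is given by
$\langle\nabla_iF,u\rangle=-\xi\wedge\langle du,du(e_i)\rangle$. The contribution is at
least
\[
r^2\sum_{i,j<n}\langle du(e_i),du(e_j)\rangle^2\geq\frac{r^2|d_Tu|^4}{n-1}
=\frac{f^2(w^2-|\partial_ru|^2)}{n-1}.
\]
\item On $\Lambda^2T^*\otimes u^\perp$ the projection is $e^i\wedge d_Tu+O(rw)$ for $i<n$,
by (\ref{dF}). The contribution is at least $(n-2)f^2/r^2-Crw^2$.
\end{itemize}
Together with (\ref{lapF}), this shows that almost everywhere
\begin{equation}
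\label{simons}
\tfrac12\Delta f^2\geq|\nabla f|^2-\frac{n-2}{n-1}\,w^2f^2+\frac{(n-2)f^2-R}{r^2},
\end{equation}
where
\[
R=W^2|r\,\partial_ru|^2+Cr\left(W^2+W\,r^2|\nabla^2u|\right).
\]

\smallskip\noindent{\it Step 3: a scale with small energy.}
Choose a Lipschitz function $0\leq\chi\leq 1$ that equals $1$ on $A_3,\dots,A_{L-4}$,
vanishes outside $A(x;4s,2^{L-2}s)$, and satisfies $r|\nabla\chi|\leq C$. Let
$\eta=\chi\,r^{1-n/2}$. We insert (\ref{simons}) in the identity
\[
\int|\nabla(\eta f)|^2=\int f^2|\nabla\eta|^2+\int\eta^2\left(|\nabla f|^2-\tfrac12\Delta f^2\right),
\]
and we apply $\de$-stability to $\eta f$. As $\frac{n-2}{(n-1)\de}\leq\frac{16}{19}$, the
result is
\[
\frac3{19}\int|\nabla(\eta f)|^2+(n-2)\int\chi^2f^2\,d\mu
\leq\int f^2|\nabla\eta|^2+\int\chi^2R\,d\mu .
\]
Estimate (\ref{L5}) on $A_2$ and $A_{L-3}$ gives
$\int f^2|\nabla\eta|^2\leq\frac{(n-2)^2}4\int\chi^2f^2\,d\mu+C$. Because $n\leq 6$, we have
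$\frac{(n-2)^2}4\leq n-2$. Thus, by Hardy's inequality on $B(x,r_0)$,
\begin{equation}
\label{hardy}
\int\chi^2f^2\,d\mu=\int\frac{(\eta f)^2}{r^2}\leq C\int|\nabla(\eta f)|^2
\leq C+C\int\chi^2R\,d\mu .
\end{equation}
Since $|r\,\partial_ru|\leq W$, for every $K>0$ we have
$W^2|r\,\partial_ru|^2\leq K^2|r\,\partial_ru|^2+K^{-1}W^5$. Then (\ref{L5}), (\ref{hess})
and (\ref{radial}) give
\[
\int\chi^2R\,d\mu\leq CK^2+C\,\frac LK+C\sum_{i<L}2^is ,
\]
and the last sum is at most $\Lambda s\leq 1$. Take $K=L^{1/3}$. As
$W^2=f^2+|r\,\partial_ru|^2$, we conclude from (\ref{radial}) and (\ref{hardy}) that
\[
\sum_{i=3}^{L-4}e(x,2^is)\leq C\int\chi^2W^2\,d\mu\leq CL^{2/3}.
\]
So $e(x,2^is)\leq CL^{-1/3}$ for some $3\leq i\leq L-4$. We fix $L$ with
$CL^{-1/3}\leq\ve_0$. Then Lemma~\ref{eps} gives $r_u(x)\geq 2^is/4>s$.
\end{proof}

For item~2 the target is fixed, and we can argue by blow-up. The next lemma uses the usual
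choice of points where the gradient is almost maximal; compare with~\cite{sc}, and
with~\cite[Section~3]{mpr} in the setting of minimal surfaces.

\begin{lemma}
\label{grad}
Suppose that every stable harmonic map $\R^n\to N$ is constant. Then there is $C=C(M,N)$
such that $|du|(y)\leq C/t$ for every harmonic map $u$ into $N$ that is stable on a ball
$B(y,t)$, either of $\R^n$ or of $M$ with $t\leq r_0$.
\end{lemma}
\begin{proof}
Otherwise there are such $u_j,y_j,t_j$ with $t_j|du_j|(y_j)\to\infty$. Let $z_j$ maximize
$\left(\frac{t_j}2-d(y_j,\cdot)\right)|du_j|$ on $\overline B(y_j,t_j/2)$. Put
$\lambda_j=|du_j|(z_j)$ and $\sigma_j=\frac12\left(\frac{t_j}2-d(y_j,z_j)\right)$. Then
$\lambda_j\sigma_j\to\infty$ and $|du_j|\leq 2\lambda_j$ on $B(z_j,\sigma_j)$. Dilate these
balls by $\lambda_j$. By elliptic estimates, a subsequence of the maps converges smoothly on
compact sets to a harmonic map $v\colon\R^n\to N$ with $|dv|(0)=1$. Stability is preserved
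by smooth limits, so $v$ contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of item~2 of Theorem~\ref{annulus}]
If the assertion fails, then for each integer $j\geq 2$ there is a harmonic map $u_j$ which
is stable on some $A(x_j;s_j,js_j)$, with $r_{u_j}(x_j)\leq s_j\leq j^{-2}$. The Liouville
property implies the hypothesis of Lemma~\ref{grad}. Hence for $j$ large,
$|du_j|\leq C/d(x_j,\cdot)$ on $A(x_j;2s_j,js_j/2)$. Let $t_j=\sqrt j\,s_j$, and dilate $M$
around $x_j$ by $1/t_j$. A subsequence of the maps converges smoothly on compact subsets of
$\R^n-\{0\}$ to a stable harmonic map, which must be constant. Along this subsequence
$e(x_j,t_j)\to 0$. By Lemma~\ref{eps}, $r_{u_j}(x_j)\geq t_j/4>s_j$ for $j$ large, a
contradiction.
\end{proof}

\begin{proposition}
\label{liouville}
If $3\leq n\leq\min\{k,6\}$, then $\esf^k$ has the Liouville property in dimension $n$.
\end{proposition}
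\begin{proof}
First let $v\colon\R^n\to\esf^k$ be a stable harmonic map. By Lemma~\ref{fields}, the
non-decreasing function $t^{2-n}\int_{B(0,t)}|dv|^2$ has a finite limit $\Theta_\infty$ as
$t\to\infty$. By Theorem~\ref{reg}, a sequence $v(t_j\,\cdot)$ with $t_j\to\infty$ converges
strongly to a smooth map $v_\infty$. For every $t>0$ we have
$t^{2-n}\int_{B(0,t)}|dv_\infty|^2=\Theta_\infty$. Letting $t\to 0$ gives
$\Theta_\infty=0$, so $v$ is constant.

Now let $v$ be stable and harmonic on $\R^n-\{0\}$. By Lemma~\ref{grad},
$|dv|(x)\leq C/|x|$. In the coordinates $x=e^t\theta$, all derivatives of $v$ are therefore
bounded on $\R\times\esf^{n-1}$, and $v_{tt}+(n-2)v_t+\Delta_\theta v$ is parallel to $v$.
Consequently, the bounded function
\[
h(t)=\int_{\esf^{n-1}}\left(|d_\theta v|^2-|v_t|^2\right)\qquad\mbox{satisfies}\qquad
h'(t)=2(n-2)\int_{\esf^{n-1}}|v_t|^2 .
\]
Thus $v_t$ is square integrable. Along suitable sequences $t_j\to+\infty$ and
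$t_j\to-\infty$, the maps $v(\cdot+t_j,\cdot)$ then converge smoothly on compact sets to
stable harmonic maps $\omega$ that do not depend on $t$.

We claim that any such $\omega$ is constant. If $n\geq 4$, cutting off in $B(0,\ve)$ shows
that $\omega$ is a stable stationary harmonic map on all of $\R^n$: a point has zero
capacity, and $\ve^{-1}\int_{B(0,\ve)}|d\omega|^2=O(\ve^{n-3})$. By Theorem~\ref{reg},
$\omega$ is smooth at the origin, hence constant. If $n=3$, apply item~1 of
Lemma~\ref{fields} to radial functions. As the best constant in Hardy's inequality on $\R^3$
is $\frac14$, we get $\int_{\esf^2}|d_\theta\omega|^2\leq 3\pi$. But a non-constant harmonic
map $\esf^2\to\esf^k$ is a branched minimal immersion, of area at least $4\pi$, for which
this integral is at least $8\pi$. This proves the claim.

By the claim, the monotone function $h$ tends to zero at both ends. So $h\equiv 0$, which
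gives first $v_t\equiv 0$ and then $d_\theta v\equiv 0$.
\end{proof}

\section{Proof of the Index Comparison Theorem.}

The annuli produced by Theorem~\ref{annulus} may overlap in an uncontrolled way, and our
next task is to select many disjoint ones. Disjoint annuli were used to produce negative
eigenvalues in~\cite{gny}. Song~\cite{so} counted annuli on all scales against the index of
a minimal hypersurface, and the count of vertices in a tree of scales below is akin to the
one of Benjamini and Schramm~\cite{bs}.

\begin{proposition}
\label{count}
Let $\Lambda\geq 2$ and let $\rho\colon M\to(0,1]$ be $1$-Lipschitz. Then there are
$\ell\geq 0$ pairwise disjoint annuli $A(x_i;s_i,\Lambda s_i)$, with
$\rho(x_i)\leq s_i\leq\Lambda^{-2}$, such that
\[
\int_M\rho^{-n}\leq C\,(1+\ell),
\]
where $C$ depends only on $M$ and $\Lambda$.
\end{proposition}
\begin{proof}
Define $t_j=(16\Lambda^3)^{-j}$ and $d_j=8\Lambda^2t_j$, so that
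$d_{j+1}=t_j/(2\Lambda)$. For $j\geq 1$, let $Z_j=\{\rho\leq t_j\}$, and let $P_j$ be a
maximal subset of $Z_j$ whose points are at mutual distance at least $d_j$. The balls of
radius $d_j$ centered at the points of $P_j$ cover $Z_j$. The sets $P_j$ are finite, and
they are empty for $j$ large. Let $P$ be their disjoint union and let $p$ be its
cardinality. Then
\begin{equation}
\label{layer}
\int_M\rho^{-n}\leq t_1^{-n}\Vol(M)+\sum_{j\geq 1}t_{j+1}^{-n}\Vol(Z_j)\leq C\,(1+p).
\end{equation}

To each $y\in P_{j+1}$ assign a nearest point $x\in P_j$, and call $y$ a {\it child} of $x$.
Notice that if $x\in P_j$, $y\in P_{j+1}$ and $d(x,y)<d_j/2$, then $y$ is a child of $x$.
There are at most $p$ children in all. Hence at least $p/2$ elements of $P$ have at most one
child.

Let $x\in P_j$ be one of these elements. Each point of $Z_{j+1}\cap B(x,d_j/4)$ is at distance
less than $d_{j+1}$ from some $y\in P_{j+1}$. Since $d(x,y)<d_j/2$, the point $y$ is the only
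child of $x$. It follows that $Z_{j+1}\cap B(x,d_j/4)$ is empty or has diameter at most
$2d_{j+1}<\Lambda t_j$. The two annuli
\[
A(x;t_j,\Lambda t_j)\qquad\mbox{and}\qquad A(x;2\Lambda t_j,2\Lambda^2t_j)
\]
lie in $B(x,d_j/4)$, and the distance between them is at least $\Lambda t_j$. So one of them,
which we call $A_x$, is disjoint from $Z_{j+1}$. Its inner radius lies between $\rho(x)$ and
$2\Lambda t_1\leq\Lambda^{-2}$, as required.

On $A_x$ we have
\[
t_{j+1}<\rho\leq t_j+d_j/4<t_{j-1}.
\]
Thus annuli that come from levels $j,j'$ with $|j-j'|\geq 2$ are disjoint. Annuli from the
same level are also disjoint, since the balls $B(x,d_j/4)$, $x\in P_j$, are. Keeping either
the even levels or the odd ones, we obtain $\ell\geq p/4$ pairwise disjoint annuli. Now
(\ref{layer}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Apply Proposition~\ref{count} to $\rho=r_u$, with $\Lambda$ given by item~2 of
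Theorem~\ref{annulus}. The map $u$ is unstable on each of the $\ell$ disjoint annuli, so
$\ind_E(u)\geq\ell$. This gives the first estimate. For the second one, the boundedness of the
second fundamental form of $N$ implies that
\[
I_u(X)\geq\sum_a\int_M\left(|\nabla X^a|^2-C|du|^2(X^a)^2\right),
\]
where the $X^a$ are the Euclidean components of $X$. It remains to apply the min-max
principle and Theorem~\ref{clr} with $V=C|du|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We start with the upper bounds. Let $\bar u$ be the mean value of $u$. Integrating the
equation gives $\int|du|^2u=0$. By the H\"older and Sobolev inequalities, applied to each
component,
\[
\int_M|du|^2\leq(1+|\bar u|^2)\int_M|du|^2=\int_M|du|^2\,|u-\bar u|^2
\leq C\,E_n(u)^{2/n}\int_M|du|^2 .
\]
Hence $E_n(u)\geq C^{-1}$, and Theorem~\ref{clr} gives
$\ind_S(u)+\nul_S(u)\leq C\,E_n(u)$. As $I_u$ is a restriction of the direct sum of $k+1$
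copies of $Q_u$, we also have $\ind_E(u)+\nul_E(u)\leq C(k+1)E_n(u)$.

Next apply Proposition~\ref{count} to $\rho=r_u$, with $\Lambda$ given by item~1 of
Theorem~\ref{annulus}. We obtain
\begin{equation}
\label{ell}
E_n(u)\leq\int_Mr_u^{-n}\leq C\,(1+\ell),
\end{equation}
together with $\ell$ Lipschitz functions $f_i$ with pairwise disjoint supports such that
$\int|\nabla f_i|^2<\frac{19}{20}\int|du|^2f_i^2$. In particular $\ind_S(u)\geq\ell$. Also
$\ind_S(u)\geq 1$, since $Q_u(1)<0$. This proves item~1 and the first inequality of item~3.

Let $\rho_0$ be the minimum of $r_u$, attained at $x$. Then $r_u\leq 2r$ outside
$B(x,\rho_0)$. If $\rho_0<r_0$, integration over $A(x;\rho_0,r_0)$ gives
$\log(r_0/\rho_0)\leq C\int_Mr_u^{-n}\leq C\ind_S(u)$. As $\max|du|\leq 1/\rho_0$, item~3
follows.

It remains to prove the lower bound in item~2. Item~2 of Lemma~\ref{fields}, with $f=1$ and
$\de=0$, gives
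\begin{equation}
\label{first}
\ind_E(u)\geq k-2\geq k/3 .
\end{equation}
Applied to the functions $f_i$, the same lemma gives $\ind_E(u)\geq(k-59)\ell$. If
$k\geq 120$, these two inequalities imply that $k(1+\ell)\leq 5\ind_E(u)$, and we conclude
by (\ref{ell}). For each of the finitely many values $n\leq k<120$, the bound follows from
Proposition~\ref{liouville}, Theorem~\ref{general} and (\ref{first}).
\end{proof}

\section{Applications of Theorem~\ref{main}.}

Throughout this section $3\leq n\leq 6$, and $C$ depends only on $M$.

Karpukhin and Stern~\cite{ks} proved that, for $n\leq 5$ and $k$ large, the harmonic maps
$M\to\esf^k$ of Morse index at most $k+1$ lie in great spheres of bounded dimension. This
{\it stabilization} is what identifies their min-max maps with maximizers of the first
eigenvalue. They point out that their argument does not carry over to the maps of index at
most $2k+2$ which are associated with the second eigenvalue. The next theorem removes the
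restriction on the index, includes the dimension $n=6$, and gives a linear bound.

\begin{theorem}[Stabilization Theorem]
\label{stab}
Let $k\geq n$ and $m\geq 1$ be integers, and let $u\colon M\to\esf^k$ be a non-constant
harmonic map with $\ind_E(u)\leq m(k+1)$. Then:
\begin{enumerate}
\item $u(M)$ lies in a great sphere of dimension at most $Cm$.
\item If $k\geq Cm^2$, then $\ind_S(u)\leq m$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $d$ be the dimension of the linear span of $u(M)$. The components of $u$ lie in the kernel
of $Q_u$. By Theorem~\ref{main},
\[
d\leq\nul_S(u)\leq C\,E_n(u)\leq C\,\ind_E(u)/k\leq C_1m,
\]
with $C_1=C_1(M)$. This is item~1. Every function with values in the orthogonal complement of
the span is a variation of $u$, so $\ind_E(u)\geq(k+1-d)\ind_S(u)$. If $\ind_S(u)\geq m+1$,
this forces $k+1\leq d(m+1)\leq 2C_1m^2$, which proves item~2.
\end{proof}

Given a smooth density $\beta\geq 0$ on $M$, not identically zero, let
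$0=\lambda_0(\beta)<\lambda_1(\beta)\leq\dots$ be the eigenvalues of the problem
$-\Delta f=\lambda\beta f$, and let
\[
{\cal V}_m=\sup_\beta\ \lambda_m(\beta)\int_M\beta .
\]
For each $m\geq 1$, this supremum is attained by a density $\beta_m=|du|^2$, where $u$ is a
smooth harmonic map into some finite-dimensional sphere and $\lambda_m(\beta_m)=1$. This was
proved in~\cite{ks} for $m=1$, $n\leq 5$, and in general by Vinokurov~\cite{vi}. On a surface,
multiplicities are bounded in terms of the topology, but Colin de Verdi\`ere~\cite{cv} showed
that this fails in higher dimensions. For the densities $\beta_m$ we have the following
substitute.

\begin{corollary}
\label{dens}
For every $m\geq 1$ and every $\beta_m$ as above:
\begin{enumerate}
\item The eigenvalue $\lambda_m(\beta_m)$ has multiplicity at most $Cm$.
\item The probability density $\beta_m/\int_M\beta_m$ has $L^{n/2}$-norm at most $C$. In
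particular, all weak limits of these densities as $m\to\infty$ are absolutely continuous.
\end{enumerate}
\end{corollary}
\begin{proof}
Since $\lambda_m(\beta_m)=1$, we have $\ind_S(u)\leq m$, and the multiplicity equals
$\nul_S(u)$. By Theorem~\ref{main}, $\nul_S(u)\leq C\,E_n(u)\leq Cm$ and
$\|\beta_m\|_{L^{n/2}}=E_n(u)^{2/n}\leq Cm^{2/n}$. Finally, comparison with the constant
density and Weyl's law give $\int_M\beta_m={\cal V}_m\geq C^{-1}m^{2/n}$.
\end{proof}

\begin{corollary}
Every non-constant harmonic map $u\colon M\to\esf^k$ with $k\geq n$ satisfies
$\nul_E(u)\leq C\ind_E(u)$. If $k=n$ and $M$ is oriented, then
$|\deg u|\leq C\ind_E(u)$.
\end{corollary}
\begin{proof}
Both inequalities follow from item~2 of Theorem~\ref{main}, because the Jacobian of $u$ is at
most $|du|^n$ in absolute value.
\end{proof}

\begin{remark}
{\rm
For $n\geq 7$, the radial projection of $\esf^n$ onto its equator is singular at the two poles,
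has spectral index $2$ and realizes ${\cal V}_2$; see~\cite{vi}. Its energy density is not in
$L^{n/2}$. So item~2 of Corollary~\ref{dens} fails in every dimension $n\geq 7$. Item~2 of
Theorem~\ref{main} fails for $k=2$: on the product of $\esf^2$ with a torus, the compositions
of the first projection with rational maps are stable and have arbitrarily large energy. We do
not decide whether that item holds when $3\leq k<n$.
}
\end{remark}

\end{document}
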